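\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\def\cX{\mathcal X}
\def\cO{\mathcal O}
\def\cY{\mathcal Y}
\def\bp{\mathbb P}
\def\ba{\mathbb A}
\def\bz{\mathbb Z}
\def\bq{\mathbb Q}
\def\bF{\mathbb F}
\def\bt{\mathbb T}
\def\go{\mathfrak o}
\def\gp{\mathfrak p}
\def\GL{\mathrm{GL}}
\def\rH{\mathrm H}
\def\Hom{\mathrm{Hom}}
\def\bsh{\backslash}

\swapnumbers
\newtheorem{fact}{Fact}[subsection]
\newtheorem{lem}[fact]{Lemma}
\newtheorem{prop}[fact]{Proposition}
\newtheorem{claim}[fact]{Claim}
\newtheorem{cor}[fact]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{setup}[fact]{Set Up}
\newtheorem{setuprev}[fact]{Set Up/Revision}
\newtheorem{example}[fact]{Example}
\numberwithin{equation}{section}

\title{Uniformisation of wild champs of dimension one}
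\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of characteristic $p$, a smooth separated Deligne--Mumford champ (stack) of dimension one is the quotient of a curve by a finite group, except possibly when it is proper of positive Euler characteristic. The stabilisers may be arbitrarily wild. It follows that Galois extensions prescribed at finitely many points of a projective curve come from a Galois cover with no other branching if and only if either the Riemann--Hurwitz formula predicts positive genus, or they are those of a finite subgroup of $\mathrm{PGL}_2$. This answers a question of Kumar and Parameswaran, and decides exactly when the auxiliary branch point in the Katz--Gabber theorem can be removed. It also gives, in every positive characteristic, the theorem of the sphere for one dimensional orbifolds asked for by McQuillan. The covers come from automorphic forms on $\GL_n$, which are constructed by a Poincar\'e series all of whose Kloosterman terms vanish.
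\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{F.A.Q.}

\subsection{The results}

\subsubsection{What is the main theorem?}
Let $k$ be algebraically closed of characteristic $p>0$. By a \emph{curve champ} we mean a connected, smooth, separated Deligne--Mumford champ $\cX/k$ of finite type and dimension one. It is an \emph{orbifold} if its generic stabiliser is trivial. It is \emph{developable} if it has a finite \'etale cover by a curve, or equivalently if it is $[Y/\Gamma]$ for a finite group $\Gamma$ acting on a smooth curve $Y$.

Every curve champ is a gerbe over an orbifold. An orbifold, in turn, amounts to a smooth curve $C$ together with a finite Galois extension $L_x$ of the complete local field $K_x$ at each $x\in C(k)$, almost all of them trivial. Write $e_x$ for the degree of $L_x/K_x$ and $d_x$ for the exponent of its different. When $C$ is proper of genus $g$, put
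\begin{equation}\label{eq:chi}
\chi=2-2g-\sum_x\frac{d_x}{e_x}.
\end{equation}

\begin{thmA}
A curve champ is developable if and only if it is not proper, or has $\chi\leq 0$, or is the quotient of $\bp^1$ by a finite group.
\end{thmA}

\subsubsection{Can this be said without champs?}
Yes. It is an existence theorem for covers with exactly prescribed wild ramification.

\begin{thmB}
Let $C/k$ be a connected smooth projective curve, and let $L_x/K_x$ be finite Galois extensions, almost all trivial. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a connected finite Galois cover $Y\to C$ whose completions over $x$ are $L_x$, for every $x$.
\item[(b)] Either $\chi\leq 0$, or $(C,(L_x))$ is the branch datum of $\bp^1\to\bp^1/\Gamma$ for a finite subgroup $\Gamma\subset\mathrm{PGL}_2(k)$.
\end{enumerate}
\end{thmB}

The finite subgroups of $\mathrm{PGL}_2(k)$ were listed by Dickson, so the criterion is explicit. For example, by \ref{cor:line}, a Galois extension of $k((1/t))$ of degree $e$ and different exponent $d$ is the completion at infinity of an \'etale Galois cover of the affine line if and only if $e$ is a power of $p$ or $d>2e$.

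\subsubsection{What does it say about homotopy?}
It gives the theorem of the sphere in dimension one. Homotopy groups are those of the pro-finite \'etale homotopy type.

\begin{thmC}
{\rm (a)} A curve champ which is not proper, or has $\chi\leq0$, is a $\mathrm K(\pi,1)$.

{\rm (b)} A proper orbifold $\cO$ with $\chi>0$ has finite $\pi_1$. Its universal cover is a sphere, tear drop or football: it has moduli $\bp^1$ and at most two non-trivial stabilisers. At most one of these, say $I$, is wild, and, with $I=1$ if there is none,
\[
\pi_2(\cO)\simeq \rH_2(I,\bz)\times\prod_{\ell\neq p}\bz_\ell .
\]
\end{thmC}

\subsubsection{Isn't this classical?}
Over $\mathbb C$ it is. For orbifolds it is Fenchel's conjecture, proved by Bundgaard--Nielsen and Fox, \cite{BuN}, \cite{Fox}. Arbitrary complex curve champs are treated by Behrend--Noohi, \cite{BeN}.

In characteristic $p$, McQuillan asks for the theorem of the sphere for all one dimensional algebraic orbifolds, \cite[F.A.Q.]{McQ}. He settles the tame case for $p\geq5$ by specialisation, and leaves it open for $p=2,3$. In characteristic $2$ the Feit--Thompson theorem shows that the prime to $p$ quotients required by that method need not exist. The tame case is stated for all $p$ in \cite[2.36]{KP}, again by appeal to specialisation.

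The substance of Theorem A, however, is the wild case. Kumar and Parameswaran call a developable orbifold \emph{geometric} and ask which orbifolds are so, \cite[2.34]{KP}. They treat purely wild data, and data that can be assembled from Harbater--Katz--Gabber covers, \cite{Ha}, \cite{Ka}. Those covers realise any one local extension at $\infty\in\bp^1$, at the price of a tame branch point at $0$ with the same tame index. Formal patching gives \'etale covers of the affine line with all sufficiently large conductors for certain groups, \cite{Pr}, but it does not prescribe the local extension. The essential new case is therefore $\bp^1$ with one wild point and at most one other point, the tame indices being different. The underlying tame orbifold is then itself not developable, and the stabiliser may have no $p$-group quotient, so there may be no cyclic cover with which to begin.

\subsection{The method}

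\subsubsection{Where do the covers come from?}
From $\ell$-adic local systems, reduced modulo a power of $\ell$. We specialise to a finite field and look for a local system of rank $n$ whose monodromy at each $x$ is a multiple of the regular representation of $\mathrm{Gal}(L_x/K_x)$. By Lafforgue's theorem it is enough to find a non-zero automorphic function on $\GL_n$ of the matching local types.

\subsubsection{Why should an automorphic form know the sign of $\chi$?}
We take a Poincar\'e series and compute its Whittaker coefficient. This is a non-zero diagonal term plus Kloosterman terms, each of which involves a rational matrix $h$ of some size $i<n$. We show that a non-zero Kloosterman term forces the divisor of $\det h$ to have degree at least $-ni\chi$. A principal divisor has degree $0$, so for $\chi<0$ all such terms vanish.

The local estimate behind this is \ref{prop:support}. It reads the support of a test function off Rankin--Selberg $\gamma$-factors, so it needs no explicit description of supercuspidal representations and is uniform in $p$. The regular representation is reducible, which causes two difficulties. First, unipotent monodromy has to be excluded. This is done by an element of the Bernstein centre, \eqref{eq:D}, which also converts Plancherel measure into Haar measure on unitary groups. Second, the $\gamma$-factors have poles. Their effect is controlled by a Toeplitz determinant, together with the inequality \ref{lem:cond} on conductors.

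\subsubsection{Which ideas are borrowed?}
Producing local systems and field extensions from automorphic forms goes back to Drinfeld, \cite{Dr}; for number fields see Chenevier, \cite{Che}. Killing the off-diagonal terms of a Poincar\'e series by the product formula is the method of Henniart--Lomel\'i and Gan--Lomel\'i, \cite{GL}, who globalise supercuspidals at the cost of auxiliary tame ramification. Our test function is an average of Howe vectors, whose relation to $\gamma$-factors is familiar from local converse theorems, \cite{Chai}. For $\GL_2$, it is known from \cite{Hu} and \cite{HPY} that prescribing local components pushes Kloosterman sums to large moduli. Lemma \ref{lem:cond} is in the spirit of Heiermann's ultrametric inequality, \cite{Hei}.

\subsubsection{What is not proved?}
We do not prescribe the Galois group of the cover, nor do we bound its order.

\renewcommand{\thesection}{\Roman{section}}
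\renewcommand{\thesubsection}{\Roman{section}.\alph{subsection}}

\section{Local theory}\label{S:I}

\subsection{Conductors}

\begin{setup}\label{setup:local}
Let $K$ be a local field of characteristic $p$, with integers $\go$, maximal ideal $\gp$, valuation $v$ and residue field $\bF_q$. Let $\tau$ be a complex representation, of dimension $n\geq2$ and trivial determinant, of the group of a finite totally ramified Galois extension of $K$. Decompose it into irreducibles,
\[
\tau=\bigoplus_\rho\rho^{\oplus m_\rho},\qquad m_\rho\geq1,\qquad n_\rho:=\dim\rho .
\]
We view these as representations of the Weil group of $K$. They remain irreducible and pairwise distinct on the inertia group $I_K$. With $a(-)$ the Artin conductor, put
\[
\delta(\tau):=\min_\rho\frac{a(\rho^\vee\otimes\tau)}{n\,n_\rho}.
\]
\end{setup}

\begin{example}\label{ex:reg}
Suppose the extension has degree $e$ and different exponent $d$, and that $\tau$ is an even multiple of its regular representation $R$. Then $\det\tau=1$. Since $\rho^\vee\otimes R=R^{\oplus n_\rho}$ and $a(R)=d$, \cite[VI]{Se}, we have $\delta(\tau)=d/e$.
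\end{example}

\begin{lem}\label{lem:cond}
Let $\sigma$ be a smooth representation of the Weil group of dimension $i$, $0<i<n$. Then some constituent $\rho$ of $\tau$ satisfies both
\[
\dim(\rho\otimes\sigma)^{I_K}<m_\rho
\qquad\text{and}\qquad
a(\rho\otimes\sigma)\geq i\,n_\rho\,\delta(\tau).
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be a finite quotient of $I_K$ through which $I_K$ acts on $\tau$ and $\sigma$. Let $\Gamma=\Gamma_0\supseteq\Gamma_1\supseteq\dots\supseteq\Gamma_s=1$ be its lower ramification filtration, so that
\begin{equation}\label{eq:artin}
a(V)=\sum_{j\geq0}\frac{|\Gamma_j|}{|\Gamma|}\bigl(\dim V-\dim V^{\Gamma_j}\bigr).
\end{equation}
By Clifford's theorem, the restrictions of two irreducibles of $\Gamma$ to the normal subgroup $\Gamma_j$ are either disjoint or have proportional characters. In the second case say that they lie in the same $j$-class. For a $j$-class $B$, let $V_B\subseteq V$ be the sum of the isotypic components belonging to $B$. Then
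\begin{equation}\label{eq:clifford}
\dim\Hom_{\Gamma_j}(\rho,V)=\frac{\dim\mathrm{End}_{\Gamma_j}(\rho)}{\dim\rho}\,\dim V_B,\qquad\rho\in B.
\end{equation}

Call $B$ \emph{light} if $\tau_B\neq0$ and $\dim(\sigma^\vee)_B/i\leq\dim\tau_B/n$. There is a single $s$-class, and it is light. A light $(j+1)$-class is a disjoint union of $j$-classes, and by additivity one of these is light. The $0$-classes are singletons, so there is a constituent $\rho$ of $\tau$ whose $j$-class is light for every $j$. By \eqref{eq:clifford},
\[
\frac1i\dim(\rho\otimes\sigma)^{\Gamma_j}\leq\frac1n\dim(\rho^\vee\otimes\tau)^{\Gamma_j}
\qquad\text{for all }j.
\]
The case $j=0$ gives $\dim(\rho\otimes\sigma)^{I_K}\leq im_\rho/n<m_\rho$. Substituting in \eqref{eq:artin} gives $a(\rho\otimes\sigma)/i\geq a(\rho^\vee\otimes\tau)/n\geq n_\rho\delta(\tau)$.
\end{proof}

\subsection{A wave packet}

\begin{setuprev}\label{setup:packet}
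Let $G=\GL_n(K)$. Let $N$ be the group of upper unipotent matrices, and $P$ the group of matrices with last row $(0,\dots,0,1)$. Fix a non-trivial character $\psi$ of $K$, and let $c$ be the largest integer such that $\psi$ is trivial on $\gp^{-c}$. For $u\in N$ write $\psi(u)=\psi(\sum_j u_{j,j+1})$.

Let $\pi_\rho$ be the unitary supercuspidal representation of $\GL_{n_\rho}(K)$ attached to $\rho$ by the local Langlands correspondence, \cite{LRS}. Since the $\rho$ are irreducible and distinct on $I_K$, the unramified twists $\pi_\rho[y]:=\pi_\rho\otimes y^{v(\det)}$ are pairwise non-isomorphic as $\rho$ and $y\in\mathbb C^\times$ vary. For $z=(z_{\rho j})\in\prod_\rho(\mathbb C^\times)^{m_\rho}$, let $\pi_z$ be the normalised parabolic induction of $\bigotimes_{\rho,j}\pi_\rho[z_{\rho j}]$. Its central character is
\begin{equation}\label{eq:central}
\omega_z(b)=\prod_{\rho,j}z_{\rho j}^{\,n_\rho v(b)}.
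\end{equation}
For $z$ in the compact torus $\bt=\{|z_{\rho j}|=1\}$, the representation $\pi_z$ is irreducible, tempered and generic, and we identify it with its $\psi$-Whittaker model. Give $\bt$ the probability measure
\[
d\lambda(z)=\prod_\rho\Bigl(\frac1{m_\rho!}\prod_{j\neq l}\bigl(1-z_{\rho j}/z_{\rho l}\bigr)\Bigr)dz,
\]
where $dz$ is normalised Haar measure. We use three standard facts.

(a) \emph{The Bernstein centre}, \cite{Be1}. A regular function on the variety of supercuspidal supports acts on every smooth representation of $G$, and commutes with all $G$-maps. On a representation parabolically induced from an irreducible one, it acts by its value at the supercuspidal support. Let $D$ be the element whose value at the support of $\pi_z$ is
\begin{equation}\label{eq:D}
D(z)=\prod_\rho\prod_{j\neq l}\bigl(1-q^{-1}z_{\rho j}/z_{\rho l}\bigr),
\end{equation}
and which is zero on all other components.

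(b) \emph{The Plancherel formula}, \cite[VIII.1.1]{Wa}. For $f\in C_c^\infty(G)$ and $\check f(g)=f(g^{-1})$,
\[
f(g)=\int\mathrm{tr}\bigl(\pi(g)\pi(\check f)\bigr)\,d\mu(\pi),
\]
the integral being over the tempered dual. The tempered representations on which $D\neq0$ are the $\pi_z$ with $z\in\bt$, because any other one in this component is induced from a product involving a generalised Steinberg representation of length at least $2$. On $\bt$, the measure $d\mu$ is a positive constant times $D(z)^{-1}d\lambda(z)$, \cite[\S\S2, 4]{AP}.

Let $G$ act on $C_c^\infty(G)$ by right translation. Translating $f$ by $g$ replaces $\pi(\check f)$ by $\pi(g)\pi(\check f)$, so applying $D$ to $f$ multiplies $\pi(\check f)$ by $D(\pi)$. Hence, for a constant $\kappa>0$,
\begin{equation}\label{eq:planch}
(Df)(g)=\kappa\int_\bt\mathrm{tr}\bigl(\pi_z(g)\pi_z(\check f)\bigr)\,d\lambda(z).
\end{equation}

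(c) \emph{Bernstein's inner product}, \cite[\S6]{Be2}. On the Whittaker model of an irreducible unitary generic representation, $\langle W_1,W_2\rangle=\int_{N\bsh P}W_1\overline{W}_2$ converges and is a $G$-invariant inner product. In particular, restriction to $P$ is injective on the model.
\end{setuprev}

For an integer $r>|c|$, consider Howe's group
\[
J_r=\bigl\{g:\ (g-1)_{jl}\in\gp^{\,r+(2r+c)(j-l)}\ \text{for all }j,l\bigr\},
\]
which is a diagonal conjugate of $1+\gp^rM_n(\go)$. The formula $\theta_r(g)=\psi(\sum_jg_{j,j+1})$ defines a character of $J_r$, because the cross terms in the superdiagonal entries of a product lie in $\gp^{-c}$. We have $J_r=N_rB_r$, where $N_r=N\cap J_r$ and $B_r$ is the subgroup of lower triangular matrices in $J_r$. As $r$ grows, $N_r$ increases to $N$ and $B_r$ decreases to $1$. A \emph{Howe function of level $r$} is a function $H$ on $G$ such that
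\[
H(ugy)=\psi(u)\theta_r(y)H(g),\qquad u\in N,\ y\in J_r.
\]
The next two facts are well known, cf.\ \cite{Chai}. We include the proofs because uniformity in $z$ is needed.

\begin{fact}\label{fact:howe}
The restriction to $P$ of a Howe function of level $r$ is supported in $N(B_r\cap P)$. In particular it is determined by $H(1)$, and it is supported where $|\det|=1$.
\end{fact}

\begin{proof}
Suppose $H(\mathrm{diag}(h,1))\neq0$ with $h\in\GL_{n-1}(K)$. Let $u\in N_r$ differ from $1$ only in its last column. Moving $u$ across $\mathrm{diag}(h,1)$ gives $\psi(\sum_{l<n}h_{n-1,l}u_{ln})=\psi(u_{n-1,n})$. As this holds for all such $u$, the $l$th entry of the last row of $h-1$ lies in $\gp^{\,r+(2r+c)(n-1-l)}$. So $h$ has the same last row as some $y\in J_r\cap\GL_{n-1}(K)$, and $hy^{-1}$ has last row $(0,\dots,0,1)$. By induction on $n$ the support lies in $N(J_r\cap P)=N(B_r\cap P)$.
\end{proof}

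\begin{fact}\label{fact:exist}
There is an $r_0$ such that for all $r\geq r_0$ and all $z\in\bt$, the model $\pi_z$ contains a unique Howe function $H_{z,r}$ of level $r$ with $H_{z,r}(1)=1$. If $U\in\pi_z$ is fixed by $B_r$, then
\begin{equation}\label{eq:proj}
\int_{N_r}\psi^{-1}(u)\,\pi_z(u)U\,du=\mathrm{vol}(N_r)\,U(1)\,H_{z,r}.
\end{equation}
\end{fact}

\begin{proof}
By \ref{fact:howe} and \ref{setup:packet}(c), evaluation at $1$ is injective on the $\theta_r$-eigenspace of $\pi_z$. If $U$ is fixed by $B_r$, the left side of \eqref{eq:proj} is $\mathrm{vol}(N_r)$ times the projection of $U$ to this eigenspace, and its value at $1$ is $\mathrm{vol}(N_r)U(1)$. Taking $z=(1,\dots,1)$ and any $U$ with $U(1)\neq0$, we find that the eigenspace is non-zero for this $z$ and all large $r$. Its dimension is the trace on $\pi_z$ of a fixed element of $C_c^\infty(G)$. It is therefore continuous in $z$, and so constant on $\bt$.
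\end{proof}

Write $H_z=H_{z,r_0}$.

\begin{fact}\label{fact:packet}
For each $g$, $H_z(g)$ is continuous in $z$. The function
\begin{equation}\label{eq:W}
W(g):=\int_\bt H_z(g)\,d\lambda(z)
\end{equation}
equals $DW^0$ for some $W^0$ in the compact induction $\mathrm{ind}_N^G\psi$. In particular $W$ is smooth and has compact support modulo $N$.
\end{fact}

\begin{proof}
Let $f=\theta_{r_0}/\mathrm{vol}(J_{r_0})$, extended by zero to $G$. Then $\pi_z(\check f)$ is the orthogonal projection onto the line spanned by $H_z$, so
\[
\Phi_z(g):=\mathrm{tr}\bigl(\pi_z(g)\pi_z(\check f)\bigr)=\langle\pi_z(g)H_z,H_z\rangle/\langle H_z,H_z\rangle .
\]
Being a trace, this is continuous in $z$. Fix $g$, and take $r\geq r_0$ so large that $g^{-1}B_rg\subseteq\ker\theta_{r_0}$, a condition independent of $z$. Apply \eqref{eq:proj} to $U=\pi_z(g)H_z$ and pair with $H_z$ to get
\[
\int_{N_r}\psi^{-1}(u)\Phi_z(ug)\,du=\kappa_rH_z(g),
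\qquad
\kappa_r=\mathrm{vol}(N_r)\frac{\langle H_{z,r},H_z\rangle}{\langle H_z,H_z\rangle}.
\]
By \ref{fact:howe}, the two inner products are the volumes of the images of $B_r\cap P$ and $B_{r_0}\cap P$ in $N\bsh P$. So $\kappa_r$ is positive and independent of $z$, which proves the continuity. Integrating over $\bt$ and using \eqref{eq:planch},
\[
\int_{N_r}\psi^{-1}(u)(Df)(ug)\,du=\kappa\kappa_rW(g).
\]
Since $Df$ has compact support, the left side equals the integral over all of $N$ once $r$ is large. Taking $g=1$ shows that $\kappa_r$ is eventually constant. Thus $W$ is a positive multiple of the image of $Df$ under the $G$-map $C_c^\infty(G)\to\mathrm{ind}_N^G\psi$ given by integration against $\psi^{-1}$ over $N$. This map commutes with $D$.
\end{proof}

\subsection{Its support}

For $0<i<n$ and $h\in\GL_i(K)$, put
\[
w(h)=\begin{pmatrix}0&1_{n-i}\\ h&0\end{pmatrix}\in G.
\]

\begin{prop}\label{prop:support}
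Let $b\in K^\times$ and $u\in N$.
\begin{enumerate}
\item[(a)] $W(b)=1$ if $v(b)=0$, and $W(b)=0$ otherwise.
\item[(b)] If $W(b\,w(h)\,u)\neq0$, then $v(\det h)\geq ni\,(\delta(\tau)+c)$.
\end{enumerate}
\end{prop}

\begin{proof}
Item (a) follows from \eqref{eq:central}, since $d\lambda$ is invariant under simultaneous rotation of all the coordinates. For (b), put $t=v(\det h)$ and $G'=\GL_i(K)$, and let $N'\subset G'$ be the upper unipotent subgroup.

\emph{Step 1: testing against $G'$.}
Define $f_z(h')=H_z(w(h')u)$ if $v(\det h')=t$, and $f_z(h')=0$ otherwise. These functions on $G'$ transform by $\psi$ under $N'$ on the left. They are fixed on the right by an open subgroup independent of $z$.

Their supports lie in one set which is compact modulo $N'$. Indeed, let $h'=ay$ with $a=\mathrm{diag}(a_1,\dots,a_i)$ and $y\in\GL_i(\go)$, so that $w(h')u=\mathrm{diag}(1_{n-i},a)\,w(y)u$. The translates of $H_z$ by the $w(y)u$ are all fixed by one open subgroup of $G$. So $f_z(h')\neq0$ bounds the simple roots $|1/a_1|,|a_1/a_2|,\dots,|a_{i-1}/a_i|$ from above, independently of $z$. The $|a_j|$ are then bounded below, and since their product is fixed they are also bounded above.

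By hypothesis, $f:=\int\omega_z(b)f_z\,d\lambda(z)$ does not vanish at $h$. A non-zero element of $\mathrm{ind}_{N'}^{G'}\psi$ pairs non-trivially with the $\psi^{-1}$-Whittaker model of some irreducible generic representation, \cite[3.2]{JPSS1}. So there is such a representation $\pi'$ of $G'$, and a $W'$ in its model, with
\begin{equation}\label{eq:nonzero}
\int_\bt\omega_z(b)\Bigl(\int_{N'\bsh G'}f_zW'\Bigr)d\lambda(z)\neq0.
\end{equation}

\emph{Step 2: the functional equation.}
Put $T=q^{-s}$. Apply the local functional equation, \cite[2.7]{JPSS2}, to $\pi_z(u)H_z$ and $W'$, in the form which has no unipotent integration on the dual side. It is the identity of rational functions of $T$
\begin{multline*}
\int_{N'\bsh G'}H_z(w(h')u)\,W'(h')\,|\det h'|^{s-1+\frac{n-i}2}\,dh'\\
=\omega_{\pi'}(-1)^{n-1}\gamma(s,\pi_z\times\pi',\psi)
\iint H_z\left(\begin{pmatrix}g&0&0\\ x&1_{n-i-1}&0\\0&0&1\end{pmatrix}u\right)W'(g)\,|\det g|^{s-\frac{n-i}2}\,dx\,dg .
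\end{multline*}
Here $g$ runs over $N'\bsh G'$ and $x$ over $(n-i-1)\times i$ matrices. The first integral converges for $|T|$ large, and the second for $|T|$ small.

The second integral involves only the restriction of $H_z$ to $P$. By \ref{fact:howe} it therefore depends on neither $z$ nor $s$. Consequently $\int f_zW'$ is a constant, independent of $z$, times the coefficient of $T^t$ in the expansion of $\gamma(s,\pi_z\times\pi',\psi)$ at $T=\infty$. By \eqref{eq:nonzero}, the coefficient of $T^t$ in
\[
\Theta(T):=\int_\bt\omega_z(b)\,\gamma(s,\pi_z\times\pi',\psi)\,d\lambda(z),\qquad|T|\gg0,
\]
is not zero.

\emph{Step 3: computing $\Theta$.}
Let $\sigma$ be the semisimple representation of the Weil group attached to the supercuspidal support of $\pi'$. The $\gamma$-factors are multiplicative, \cite[3.1]{JPSS2}, and are preserved by the local correspondence, \cite{LRS}. So $\gamma(s,\pi_z\times\pi',\psi)=\prod_{\rho,j}\gamma_\rho(z_{\rho j}T)$, where, by \cite[\S3]{Ta},
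\[
\gamma_\rho(T)=\gamma(s,\rho\otimes\sigma,\psi)
=\epsilon_\rho T^{A_\rho}\prod_{l=1}^{r_\rho}\frac{1-\eta_{\rho l}T}{1-(q\eta_{\rho l}T)^{-1}}.
\]
Here $\epsilon_\rho$ and the $\eta_{\rho l}$ are non-zero constants, and
\[
r_\rho=\dim(\rho\otimes\sigma)^{I_K},\qquad A_\rho=a(\rho\otimes\sigma)+c\,i\,n_\rho .
\]
Expand the product over $l$ at $T=\infty$ as $\sum_y\beta_\rho(y)T^y$, and put $\nu_\rho=-n_\rho v(b)-A_\rho$.

For a Laurent series $\phi=\sum\phi_yz^y$ convergent on the unit circle, Heine's identity says that the average of $\prod_{j=1}^m\phi(z_j)$ over the eigenvalues of the unitary group $\mathrm U(m)$ is $\det(\phi_{j-l})_{0\leq j,l<m}$. Apply it, for each $\rho$, to $\phi(z)=z^{n_\rho v(b)}\gamma_\rho(zT)$. The result is
\[
\Theta(T)=T^{-nv(b)}\prod_\rho\epsilon_\rho^{m_\rho}\det\bigl(\beta_\rho(\nu_\rho+j-l)\bigr)_{0\leq j,l<m_\rho}.
\]
Hence $t=-nv(b)$, and none of these determinants vanishes.

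\emph{Step 4: conclusion.}
Choose $\rho$ as in \ref{lem:cond}, so that $r_\rho<m_\rho$. Write the denominator of $\gamma_\rho$ as $\sum_{j=0}^{r_\rho}\alpha_jT^{-j}$, with $\alpha_0=1$. Its product with $\sum\beta_\rho(y)T^y$ is a polynomial in $T$, so
\[
\sum_{j=0}^{r_\rho}\alpha_j\beta_\rho(y+j)=0\qquad\text{for all }y<0.
\]
If $\nu_\rho$ were negative we could take $y=\nu_\rho-l$ for every column $l$. This would be a linear relation among the first $r_\rho+1\leq m_\rho$ rows of the determinant belonging to $\rho$. So $\nu_\rho\geq0$, and by \ref{lem:cond},
\[
-n_\rho v(b)\geq A_\rho\geq i\,n_\rho\,(\delta(\tau)+c).
\]
Since $t=-nv(b)$, this is (b).
\end{proof}

The unramified counterpart is elementary.

\begin{fact}\label{fact:unram}
Suppose $c=0$. Define $W^{\mathrm{nr}}(uy)=\psi(u)$ for $u\in N$, $y\in\GL_n(\go)$, and $W^{\mathrm{nr}}=0$ off $N\GL_n(\go)$. Then \ref{prop:support} holds for $W^{\mathrm{nr}}$, with conclusion $v(\det h)\geq0$ in {\rm(b)}.
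\end{fact}

\begin{proof}
Item (a) is clear. The determinant and the lower left $i\times i$ minor are invariant under $N$ on both sides. So if $b\,w(h)u\in N\GL_n(\go)$, then $nv(b)+v(\det h)=0$ and $iv(b)+v(\det h)\geq0$. Since $i<n$, this gives $v(\det h)\geq0$.
\end{proof}

\section{Global theory}\label{S:II}

\subsection{A Poincar\'e series without Kloosterman terms}

\begin{setup}\label{setup:global}
Let $F$ be the function field of a geometrically connected smooth projective curve of genus $g$ over $\bF_q$, with ad\`eles $\ba_F$. Let $S$ be a finite set of places. For $x\in S$, let $\tau_x$ be as in \ref{setup:local} over $F_x$, all of the same dimension $n$. Suppose that
\begin{equation}\label{eq:hyp}
\sum_{x\in S}\deg(x)\,\delta(\tau_x)>2-2g.
\end{equation}
\end{setup}

The goal of this section is the following.

\begin{prop}\label{prop:global}
For any prime $\ell\neq p$ there is a continuous representation of the absolute Galois group of $F$ on $\overline{\bq}_\ell^{\,n}$ which is unramified outside $S$, and whose restriction to inertia at each $x\in S$ is $\tau_x$. Here an isomorphism $\overline{\bq}_\ell\simeq\mathbb C$ is fixed.
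\end{prop}

Choose a non-trivial character $\psi=\prod\psi_x$ of $\ba_F/F$. The integers $c_x$ attached to the $\psi_x$ form a canonical divisor, so $\sum\deg(x)c_x=2g-2$. We may add places to $S$ with $\tau_x$ trivial, since then $\delta(\tau_x)=0$ and the conclusion is unchanged. So assume that $c_x=0$ off $S$.

From now on $G=\GL_n$ and $N$ denote algebraic groups. For $x\in S$ let $W_x=D_xW_x^0$ be the function \eqref{eq:W}, and for $x\notin S$ let $W_x=W_x^{\mathrm{nr}}$. Put $\mathbf W=\prod_xW_x$ and
\[
\varphi(y)=\sum_{\xi\in N(F)\bsh G(F)}\mathbf W(\xi y).
\]
Since $N(F)\bsh N(\ba_F)$ is compact, $\mathbf W$ has compact support modulo $N(F)$. The sum is therefore locally finite, and $\varphi\in C_c^\infty(G(F)\bsh G(\ba_F))$. The summation is $G(\ba_F)$-equivariant, so
\begin{equation}\label{eq:phi}
\text{$\varphi$ is fixed by $G(\go_x)$ for $x\notin S$, and is in the image of $D_x$ for $x\in S$.}
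\end{equation}

\begin{claim}\label{claim:nonzero}
$\varphi\neq0$.
\end{claim}

\begin{proof}
Give $N(F)\bsh N(\ba_F)$ volume $1$. Unfolding by the Bruhat decomposition,
\[
\int_{N(F)\bsh N(\ba_F)}\varphi(u)\psi^{-1}(u)\,du
=\sum_\xi\int_{N_\xi(F)\bsh N(\ba_F)}\mathbf W(\xi u)\psi^{-1}(u)\,du ,
\]
where $\xi$ runs over the monomial matrices in $G(F)$ and $N_\xi=N\cap\xi^{-1}N\xi$. Consider a non-zero term. Integrating first over $N_\xi(F)\bsh N_\xi(\ba_F)$ shows that $\psi(\xi u\xi^{-1})=\psi(u)$ for all $u\in N_\xi(\ba_F)$.

Let the $j$th column of $\xi$ have its non-zero entry $t_j$ in row $s(j)$. If $s(j)<s(j+1)$, the root group $(j,j+1)$ lies in $N_\xi$. The condition above then forces $s(j+1)=s(j)+1$ and $t_{j+1}=t_j$. Define $i$ by $s(i+1)=1$. By induction on $l$, we get $s(i+l)=l$ and $t_{i+l}=t_{i+1}=:b$ for $1\leq l\leq n-i$. So either $i=0$ and $\xi$ is the scalar $b$, or $0<i<n$ and $\xi=b\,w(h)$ with $h\in\GL_i(F)$.

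In the second case $\mathbf W(b\,w(h)u)\neq0$ for some $u\in N(\ba_F)$. By \ref{prop:support}(b), \ref{fact:unram} and \eqref{eq:hyp},
\[
0=\sum_x\deg(x)\,v_x(\det h)\geq ni\Bigl(\sum_{x\in S}\deg(x)\,\delta(\tau_x)+2g-2\Bigr)>0,
\]
which is absurd. The term of a scalar $b$ is $\mathbf W(b)$. By \ref{prop:support}(a) and \ref{fact:unram}, this is $1$ if $b\in\bF_q^\times$ and $0$ otherwise. The integral therefore equals $q-1$.
\end{proof}

\subsection{From the series to a local system}

\begin{proof}[Proof of \ref{prop:global}]
A non-zero element of $C_c^\infty(G(F)\bsh G(\ba_F))$ cannot be orthogonal to all cusp forms and to all convergent Eisenstein series induced from cusp forms. Indeed, its projection to some unitary central character is non-zero. The pseudo-Eisenstein series with that central character are dense in $L^2$, and they are integrals of the forms just named, \cite[II.1.10--II.1.12]{MW}.

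Pairing with such forms gives cuspidal automorphic representations $\Pi_1,\dots,\Pi_m$ of general linear groups of total rank $n$, not necessarily unitary, and a $G(\ba_F)$-map
\[
\Lambda:C_c^\infty(G(F)\bsh G(\ba_F))\longrightarrow\mathrm{Ind}(\Pi_1\otimes\dots\otimes\Pi_m)
\]
with $\Lambda\varphi\neq0$. By \eqref{eq:phi}, every $\Pi_j$ is unramified off $S$, and for $x\in S$ the scalar by which $D_x$ acts on the target is non-zero.

Fix $x\in S$. By the definition of $D_x$, the union of the supercuspidal supports of the $\Pi_{j,x}$ is $\{\pi_\rho[z_{\rho l}]\}$ for some $z$ with $D_x(z)\neq0$. By \eqref{eq:D}, no two members of this union differ by a twist by $|\det|$. The Weil--Deligne parameters of the $\Pi_{j,x}$ therefore have zero monodromy operator, and their sum restricts to $\tau_x$ on inertia.

Twisting by a character of the degree, which does not affect inertia, we may assume that each $\Pi_j$ has central character of finite order. By Lafforgue, \cite[VI.9, VII.5]{La}, such a $\Pi_j$ corresponds to an irreducible $\ell$-adic representation of the Galois group of $F$, compatibly with the local correspondence at every place. The direct sum of these representations has the required properties.
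\end{proof}

\section{Algebraic champs of dimension one}\label{S:III}

\subsection{Branch data}

\begin{setuprev}\label{setup:orb}
We recall the dictionary between orbifolds and branch data, cf.\ \cite[\S2]{KP}, \cite[\S2]{DM}. Let $\cO$ be an orbifold with moduli $C$. The fraction field $L_x$ of its complete local ring over $x$ is Galois over $K_x$, with group the stabiliser $I_x$. Let $S$ be the finite set where $I_x\neq1$.

Every branch datum arises in this way. Indeed, $L_x$ extends to an $I_x$-cover of an \'etale neighbourhood of $x$, and these covers, together with $C\bsh S$, form an atlas.

Finite \'etale covers of $\cO$ correspond, by normalisation, to finite separable covers of $C$ all of whose completions over each $x$ embed in $L_x$. Such a cover of $\cO$ is a curve if and only if all these completions equal $L_x$. In particular, for $C$ proper, item (a) of Theorem B says exactly that $\cO$ is developable. In this case $-\chi$ is the degree of the canonical bundle of $\cO$, so $\chi$ is multiplicative in finite \'etale covers.

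Write $m_x$ for the prime to $p$ part of $e_x$, and $\delta_x=d_x/e_x$. We need three standard facts.

(a) If $x\in S$ is tame then $\delta_x=1-1/e_x\geq1/2$. If $x$ is wild then $d_x\geq(e_x-1)+(e_x/m_x-1)$, so $\delta_x\geq1$.

(b) $d_x\equiv-1\pmod{m_x}$. Indeed, an element of order $m_x$ multiplies a suitable uniformiser $y$ of $L_x$ by a primitive $m_x$th root of unity. It fixes $dt=(\text{unit})\,y^{d_x}dy$, where $t$ is a uniformiser of $K_x$.

(c) (Katz--Gabber, \cite[1.4.1]{Ka}.) A Galois extension of $k((1/t))$ with tame index $m$ is the completion at $\infty$ of a Galois cover of $\bp^1$ which is tame of index $m$ over $0$ and \'etale over $\mathbb G_m$.
\end{setuprev}

\subsection{Developability}

\begin{fact}\label{fact:hyp}
A proper orbifold $\cO/k$ with $\chi<0$ is developable.
\end{fact}

\begin{proof}
Suppose first that $k=\overline{\bF}_p$. For $q$ large, $C$ is defined over $\bF_q$, with function field $F$ say, and the points of $S$ are rational. The maximal unramified extension of $F_x$ is Henselian with completion $K_x$. So, on enlarging $q$, each $L_x$ comes from a totally ramified Galois extension of $F_x$ with the same group and the same different exponent.

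Put $n=2\prod_{x\in S}e_x$, and let $\tau_x$ be $n/e_x$ copies of the regular representation of $I_x$. By \ref{ex:reg}, the hypothesis \eqref{eq:hyp} is precisely $\chi<0$. So \ref{prop:global} gives a representation
\[
\pi_1(C\bsh S)\longrightarrow\GL_n(\go_E),\qquad E/\bq_\ell\ \text{finite},
\]
under which inertia at $x$ acts through a faithful representation of $I_x$. Reduction modulo a high power of $\ell$ is injective on the finitely many finite groups $I_x$. The kernel of the reduced representation defines a connected finite Galois cover of $C$ whose completions over each $x$ are exactly $L_x$.

Now let $k$ be arbitrary. Spread $\cO$ out to a smooth proper Deligne--Mumford champ $\cO_R$ over a finitely generated $\bF_p$-algebra $R\subset k$. After localising, we may suppose that $R$ is regular and that all geometric fibres are connected orbifolds with ample canonical bundle. Let $V$ be the completed strict Henselisation of $R$ at a closed point. It is a domain containing $R$, with residue field $\overline{\bF}_p$.

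By the first case, the closed fibre of $\cO_V$ has a finite \'etale cover by a curve. This cover extends uniquely to all infinitesimal neighbourhoods of the closed fibre. By Grothendieck's existence theorem for proper champs, \cite[1.4]{Ol}, it extends to a finite \'etale cover $\cY\to\cO_V$. The inertia of $\cY$ is finite and unramified over $\cY$, so the set of points with non-trivial stabiliser is closed. This set misses the closed fibre and $\cY/V$ is proper, so it is empty.

Thus $\cO_R$ becomes developable over some algebraically closed field containing $R$. By spreading out the cover and specialising, it is already developable over the algebraic closure of the fraction field of $R$, and hence over $k$.
\end{proof}

The boundary case needs no automorphic input.

\begin{fact}\label{fact:flat}
A proper orbifold with $\chi=0$ is developable.
\end{fact}

\begin{proof}
If $g=1$ the orbifold is a curve. Otherwise $C=\bp^1$ and $\sum\delta_x=2$. If every point is tame, the signature is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Choose a coordinate $t$ with $\infty\notin S$, and let $e=\max e_x$. Then the Kummer cover $y^e=\prod_{x\in S}(t-x)^{e/e_x}$ has the required branching.

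Suppose that there is a wild point. By \ref{setup:orb}(a) and (b), a wild point with $\delta_x=1$ has $m_x=1$ and $e_x=p=2$.

If there are two wild points, both have $\delta_x=1$ and $S$ contains nothing else. By \ref{setup:orb}(c), each of the two extensions is realised by a cover with a single branch point, and we take the compositum.

If there is exactly one wild point $x$, there is at most one tame point. Indeed, two tame points would force $\delta_x=1$, hence $p=2$, and would both have order $2$, which is impossible. Let $m'$ be the order of the tame point, with $m'=1$ if there is none. Then $\chi=0$ reads $d_x=e_x+e_x/m'$. So $m'$ divides $m_x$, and $m_x/m'$ divides $d_x$. By \ref{setup:orb}(b) we get $m'=m_x$, and \ref{setup:orb}(c) applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
That (b) implies (a) is \ref{fact:hyp} and \ref{fact:flat}. Conversely, if $Y\to C$ is as in (a), with group $\Gamma$, then $2-2g(Y)=|\Gamma|\chi$. So $\chi>0$ forces $Y=\bp^1$.
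\end{proof}

\begin{proof}[Proof of Theorems A and C(a)]
If $\cX=[Y/\Gamma]$ is proper with $\chi>0$, and $Y$ is connected, then $Y=\bp^1$ as above. This gives the necessity in Theorem A.

Suppose now that $\cX$ is not proper, or that $\chi\leq0$. Let $\cX\to\cO$ express it as a gerbe over an orbifold, with generic stabiliser $H$. If $\cO$ is not proper, compactify its moduli, and at each new point prescribe an Artin--Schreier extension with $\delta_x>2$. The resulting proper orbifold has $\chi<0$. In all cases, therefore, \ref{fact:hyp} and \ref{fact:flat} give a finite \'etale cover $Y\to\cO$ by a connected smooth curve other than $\bp^1$. It is classical that such a curve is a $\mathrm K(\pi,1)$: every class of positive degree with finite coefficients dies on a finite \'etale cover.

Pull the gerbe back to $Y$. After replacing $Y$ by a finite \'etale cover, the outer action of $\pi_1(Y)$ on $H$ is trivial. The gerbe then differs from $Y\times\mathrm B_H$ by a class in $\rH^2(Y,Z)$, where $Z$ is the centre of $H$, \cite[IV.3.3.3]{Gi}. A further cover kills this class, and the gerbe then has a section. This yields a finite \'etale map $Y\to\cX$. So $\cX$ is developable, and it is a $\mathrm K(\pi,1)$ because $Y$ is.
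\end{proof}

\begin{cor}\label{cor:line}
Let $L/k((1/t))$ be Galois of degree $e$ and different exponent $d$. Then $L$ is the completion at infinity of a connected finite \'etale Galois cover of the affine line if and only if $e$ is a power of $p$ or $d>2e$.
\end{cor}

\begin{proof}
Sufficiency is \ref{setup:orb}(c) and \ref{fact:hyp}. For necessity, let $m$ be the tame index. If $d=2e$ then $m=1$ by \ref{setup:orb}(b). If $d<2e$ and the cover has group $\Gamma$, then $2=|\Gamma|(2-d/e)\geq|\Gamma|/e$. So the inertia group has index at most $2$, and is normal. It is all of $\Gamma$, because $\bp^1$ is simply connected. Its cyclic quotient of order $m$ then defines a connected tame cover of the affine line, so $m=1$.
\end{proof}

\begin{example}
Let the group of $L$ be $\bz/p\rtimes\bz/m$ with $m>1$, and let $h$ be its positive lower jump, so that $d=pm-1+h(p-1)$. By \ref{setup:orb}(b), $s=h(p-1)/m$ is an integer, and it is prime to $p$. Since $d-2e=m(s-p)-1$, we have $d>2e$ if and only if $s>p-1$. Thus $L$ occurs over the affine line if and only if its upper jump $h/m$ exceeds $1$, whatever the coefficients of its Artin--Schreier equation.
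\end{example}

\subsection{Spheres, tear drops and footballs}

\begin{proof}[Proof of Theorem C(b)]
Every proper orbifold has $\chi\leq2$. So the connected finite \'etale covers of $\cO$ have degree at most $2/\chi$, and $\pi_1(\cO)$ is finite. Replace $\cO$ by its universal cover, which leaves $\pi_2$ unchanged. Then $C=\bp^1$ and $\sum\delta_x<2$.

By \ref{setup:orb}(a) there is at most one wild point. If $S$ had three or more points, it would have exactly three, all tame, with signature $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. The corresponding polyhedral group would then have order prime to $p$, and would act on $\bp^1_k$ with quotient $\cO$. This contradicts simple connectivity, so $|S|\leq2$.

Let $\mu:\cO\to\bp^1$ be the moduli map, and put $A=\bq/\bz$. For $j>0$, the sheaf $R^j\mu_*A$ is supported on $S$, with stalks $\rH^j(I_x,A)$. Since $\rH^1(\cO,A)=0$, the Leray spectral sequence gives an exact sequence
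\[
0\to\bigoplus_x\rH^1(I_x,A)\to\rH^2(\bp^1,A)\to\rH^2(\cO,A)\to\bigoplus_x\rH^2(I_x,A)\to0 .
\]
By the Hurewicz theorem, $\rH^2(\cO,A)$ is the Pontryagin dual of $\pi_2(\cO)$. Hence $\pi_2(\cO)$ is an extension of an open subgroup of $\prod_{\ell\neq p}\bz_\ell(1)$ by $\bigoplus_x\rH_2(I_x,\bz)$. That subgroup is isomorphic to $\prod_{\ell\neq p}\bz_\ell$, which is projective, so the extension splits. Finally, a tame stabiliser is cyclic, and so has $\rH_2=0$.
\end{proof}

For tame orbifolds $\pi_2$ is prime to $p$, \cite[\S IV.a]{McQ}. For wild ones the extra factor does occur.

\begin{example}
Let $p\geq5$ and $m=p-1$. Consider the orbifold on $\bp^1$ with $S=\{\infty\}$, where $L_\infty$ is given by
\[
y^m=t,\qquad y_1^p-y_1=y,\qquad y_2^p-y_2=y^{m-1}.
\]
Its stabiliser is $I=(\bz/p)^2\rtimes\bz/m$, where $\bz/m$ acts by two mutually inverse non-trivial characters. Hence $\rH_2(I,\bz)=\bz/p$, and $I$ has no non-trivial $p$-group quotient. The positive upper jumps are $1/m$ and $(m-1)/m$. Both are less than $1$, so every Galois subextension of $L_\infty$ has $d<2e$. By \ref{cor:line}, every finite \'etale Galois cover of the orbifold is unramified over $\infty$, and hence trivial. This is therefore a simply connected tear drop with
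\[
\pi_2\simeq\bz/p\times\prod_{\ell\neq p}\bz_\ell .
\]
\end{example}

\end{document}
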